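\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bfPhi}{\mathbf{\Phi}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfb}{\mathbf{b}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\SIVP}{\mathrm{SIVP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Hardness of the random NAE-$K$-SAT and $K$-SAT problems\\ from worst-case lattice problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a worst-case to average-case reduction for the uniformly random NAE-$K$-SAT and $K$-SAT problems with $n$ variables and clause size $K\approx c\log_2 n$, for every constant $c>1$. Assume that approximating short vectors in $d$-dimensional module lattices takes quantum time $2^{d^\theta}$ in the worst case, for some $\theta>1/2$. Then just below the satisfiability threshold, where solutions exist with high probability, every polynomial time algorithm finds one with vanishing probability. At the threshold, no polynomial time algorithm decides satisfiability better than by guessing. Above it, none refutes random formulas with any polynomial number of clauses. The reduction for refutation works for clause sizes as small as a power of $\log\log n$. The results do not cover fixed $K$, or densities a constant factor below the threshold.

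Our approach is to read a Module-LWE sample through the Chinese remainder theorem. Each component depends on a small part of the secret and serves as one Boolean variable. The noise has much less than one bit of entropy per component. A sample therefore rules out most sign patterns of $K$ variables with certainty, and any such pattern is a clause satisfied by a hidden assignment.
\end{abstract}

\section{Introduction}

Random formulas near the satisfiability threshold have been a standard source of hard instances since the experiments of \cite{CKT,MSL}. The rigorous evidence for their hardness concerns restricted classes of algorithms. Gamarnik and Sudan \cite{GS} used the overlap structure of solutions to show that balanced sequential local algorithms fail on random NAE-$K$-SAT well below the threshold. Their method was later extended to low degree polynomials for random $K$-SAT \cite{BH,HS}. Above the threshold there are lower bounds for resolution \cite{CS} and for sums of squares \cite{KMOW}.

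Gamarnik and Sudan singled out a broader challenge: to show that finding solutions of such formulas is hard on average for \emph{all} efficient algorithms, on complexity-theoretic grounds. Gamarnik, Mossel and Zadik \cite{GMZ} asked for a lower bound on deciding satisfiability at the threshold, and proved one for $\mathrm{AC}^0$ circuits and random $2$-SAT. The hardness of refutation is itself widely used as a hypothesis \cite{Feige,DS}. In this paper we derive all three kinds of hardness, for growing $K$, from one worst-case assumption.

\subsection{Our setting and results}

We consider formulas with $n$ variables and $m$ independent, uniformly random clauses of size $K$. Most of our results concern $K\approx c\log_2n$ with a constant $c>1$. In this regime the threshold lies where the expected number $\mu$ of solutions is of order one \cite{FW,CF}. For $K$-SAT this means $m\approx 2^Kn\ln2$, so the formulas have polynomial size.

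Our assumption concerns the shortest independent vectors problem (SIVP) on module lattices, the worst-case problem behind Module-LWE \cite{LS}. We assume that approximating it within a quasi-polynomial factor in dimension $d$ takes quantum time at least $2^{d^\theta}$, for some $\theta>1/2$. Lattice reduction \cite{Schnorr} takes time $2^{d^{1-o(1)}}$ for this task. Under this assumption we prove the following, for both NAE-$K$-SAT and $K$-SAT.

\begin{itemize}
\item \emph{Planting} (Theorem~\ref{thm:main}). With $m=O(2^Kn)$ clauses, no polynomial time algorithm distinguishes a random formula from one with a planted solution.
\item \emph{Search} (Corollary~\ref{coro:search}). There is $\kappa>0$ such that if $\mu\to\infty$ and $\mu\le 2^{(\log_2 n)^\kappa}$, then the formula is satisfiable with high probability (w.h.p.), but every polynomial time algorithm fails w.h.p.\ to satisfy it.
\item \emph{Decision} (Corollary~\ref{coro:decision}). Inside the critical window, the answer of any polynomial time algorithm is asymptotically independent of whether the formula is satisfiable.
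\item \emph{Refutation} (Theorem~\ref{thm:refute}). No polynomial time algorithm refutes random formulas with $n^{O(1)}$ clauses. Under stronger forms of the assumption this extends to much smaller $K$, where the formulas have size $n^{1+o(1)}$.
\end{itemize}

The last three statements are about the uniform distribution, with nothing planted. To the best of our knowledge, none of these tasks had been related to a worst-case problem before.

\subsection{Techniques}

A Module-LWE sample is a pair $(a,b=\langle a,s\rangle+e)$ over the ring $\mathbb Z_q[X]/(X^N+1)$, where $a$ is uniform, $s$ is secret and $e$ has small coefficients. We take $q$ to be a product of many small primes, chosen so that the ring splits into many more than $N$ prime fields $F_u$. In the component $u$ the sample reads $b_u=\langle a_u,s_u\rangle+e_u$.

We attach to each Boolean variable a component $u$, its \emph{type}, and a vector $g$ over $F_u$. Its hidden value is one bit of $\langle g,s_u\rangle$. The vectors $a_u$ in a sample then point to a random tuple of variables, and each guess for $e$ predicts the values of all of them. The key point is that there are only $2^{o(K)}$ guesses. A sign pattern predicted by no guess is certainly not the hidden one, so we may output the clause that forbids it. Thus the hidden assignment satisfies every clause, although every sample is noisy.

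For search and decision we need more: the output must follow the usual planted distribution. The obstacle is that some tuples contain too many variables of one type, and the reduction cannot predict those variables. On such tuples it avoids more patterns than it should. We compensate by giving the same patterns extra weight on the other tuples. The remaining error has no components of order $0$ or $1$ as a function of the types. A second moment argument then shows that it disappears when the types are random and hidden.

Several ingredients are borrowed. The idea of encoding a dense sample in the \emph{positions} of a sparse constraint is due to Bangachev, Bresler, Tiegel and Vaikuntanathan \cite{BBTV}. We generate many samples from few as in \cite{Lyu,Regev}, and recover the secret one component at a time as in \cite{Regev,LPR}. The comparison of the planted and uniform models through size-biasing is standard; see \cite{AC}.

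\subsection{Contrast with earlier reductions and with the regime of fixed $K$}

The closest earlier work is \cite{BBTV}, which reduces dense noisy linear equations to sparse ones. From lattices it obtains equations over a large alphabet. For Boolean variables it starts from learning parity with noise, an average-case assumption, and the hidden assignment violates a positive fraction of the equations. We need Boolean variables and a fully satisfied formula at the same time, and this is what the ring structure provides. Subexponential lattice assumptions have also been used recently to prove hardness of learning juntas and decision trees \cite{Vardi}.

The conjecture in \cite{GS} is stronger than what we prove in three respects. (1) It concerns fixed $K$. (2) It concerns all densities above the onset of clustering, while our result on search holds in a window of relative width $(\log n)^\kappa/n$ below the threshold. (3) It asks for NP-hardness on average. On the last point, a non-adaptive worst-case to average-case reduction from an NP-complete problem to a problem in NP would collapse the polynomial hierarchy \cite{BT}.

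\subsection{Future work}

The main open question is whether search remains hard, under a standard assumption, a constant factor below the threshold. There the number of solutions is exponential, and our passage from the planted to the uniform model loses too much. It would also be interesting to reach fixed $K$, and to replace module lattices by general lattices.

\paragraph{Organization and notational conventions.}
Section~\ref{sec:statement} states the two theorems and derives the corollaries on search and decision. Section~\ref{sec:lattice} prepares the lattice problem. Section~\ref{sec:clauses} turns samples into clauses, and Section~\ref{sec:proofs} proves the theorems.

We write $L=\log_2n$ and $\ell=\log_2L$. Asymptotic notation refers to $n\to\infty$, and $\epsilon,C>0$ are arbitrary constants. The sequences $K=K(n)$ and $m=m(n)$ are computable in time $n^{O(1)}$. Algorithms may be randomized or quantum. We describe samplers with polynomial expected running time, and ignore the exponentially small error caused by truncating them.

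\section{Formal statement of main results}\label{sec:statement}

\subsection{The NAE-$K$-SAT and $K$-SAT problems}

An assignment is a vector $\sigma\in\{-1,1\}^n$. A clause is a pair $(S,y)$, where $S=(i_1,\ldots,i_K)$ is a tuple of distinct elements of $[n]$ and $y\in\{-1,1\}^K$. Let $\Gamma=\{1\}$ for $K$-SAT and $\Gamma=\{-1,1\}$ for NAE-$K$-SAT. The assignment $\sigma$ \emph{violates} the clause if $\sigma_S\in\Gamma y$, where $\sigma_S=(\sigma_{i_1},\ldots,\sigma_{i_K})$, and satisfies it otherwise. Everything below applies to both choices of $\Gamma$. A uniformly random clause is violated by a given assignment with probability
\[
p=|\Gamma|\,2^{-K}.
\]

\paragraph{Random and planted formulas.}
The formula $\bfPhi=\bfPhi(n,m)$ is a sequence of $m$ independent uniform clauses. Let $Z(\Psi)$ be the number of satisfying assignments of a formula $\Psi$, divided by $|\Gamma|$, and let
\[
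\mu=\E Z(\bfPhi)=2^n(1-p)^m/|\Gamma|.
\]
The planted formula $\bfPhi^*=\bfPhi^*(n,m)$ is obtained by choosing $\sigma$ uniformly and then choosing $m$ independent uniform clauses among those satisfied by $\sigma$. Directly from the definitions,
\begin{equation}\label{eq:sizebias}
\pr(\bfPhi^*=\Psi)=\pr(\bfPhi=\Psi)\,Z(\Psi)/\mu,
\end{equation}
and given $\bfPhi^*=\Psi$ the assignment $\sigma$ is uniform among the solutions of $\Psi$.

A \emph{refutation algorithm} runs in polynomial time, outputs ``unsatisfiable'' or ``don't know'', and never outputs ``unsatisfiable'' on a satisfiable formula.

\subsection{Module lattices and the main results}

Let $N$ be a power of two and $R=\mathbb Z[X]/(X^N+1)$. A \emph{module lattice} of degree $N$ and rank $r$ is an $R$-submodule of $R^r$ of finite index. Listing coefficients makes it a lattice of dimension $d=Nr$. The problem $\SIVP_\gamma$ asks, given a basis, for $d$ linearly independent lattice vectors whose largest length is within a factor $\gamma$ of the least possible. Running times for this problem omit a factor polynomial in the input length.

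\begin{definition}
For $0<\theta<1$, hypothesis $\mathrm H(\theta)$ is the following statement. There is no quantum algorithm which, for infinitely many pairs $N\le r$, solves $\SIVP_\gamma$ with $\gamma=2^{(\log_2d)^5}$ on every module lattice of degree $N$ and rank $r$ in time $2^{d^\theta}$.
\end{definition}

\begin{theorem}\label{thm:main}
Assume $\mathrm H(\theta)$ for some $\theta>1/2$, and fix $0<\kappa<2-1/\theta$. Let $(1+\epsilon)L\le K\le CL$ and $m\le C2^Kn$. Then for every polynomial time algorithm $\mathcal A$ and all large $n$,
\[
\big|\pr(\mathcal A\text{ accepts }\bfPhi^*(n,m))-\pr(\mathcal A\text{ accepts }\bfPhi(n,m))\big|\le 2^{-L^\kappa}.
\]
\end{theorem}

\begin{theorem}\label{thm:refute}
Let $\ell^3\le K\le CL$ and $m\le 2^{CK}n$. Suppose that some refutation algorithm refutes $\bfPhi(n,m)$ with probability not tending to zero. Then, for infinitely many $n$, a quantum algorithm solves $\SIVP_\gamma$ in time $2^{O(L)}$ on all module lattices of some degree $N$ and rank $r\ge N$, where
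\[
d=Nr=\Theta(KL/\ell^3),\qquad \gamma=2^{O(\log^4d)}.
\]
In particular, no such refutation algorithm exists if $K\ge L^\delta$ and $\mathrm H(\theta)$ holds for some $\theta>1/(1+\delta)$.
\end{theorem}

For $K=\Theta(L)$ the bound on $m$ allows every polynomial. For $K\approx\ell^{a}$ the running time is $2^{O(d/\log^{a-3}d)}$. This would beat block reduction \cite{Schnorr}, which takes time $2^{\Theta(d/\log^3d)}$ for $\gamma=2^{\Theta(\log^4 d)}$, as soon as $a>6$.

\paragraph{On the assumption.}
The recent subexponential algorithms for $3$-SAT (see \cite{Maj} for an account) and for LWE with very small noise \cite{LV} save at most polylogarithmic factors in the exponent. Savings of this size would not affect $\mathrm H(\theta)$. Efficient quantum attacks on related problems have been claimed, for example in \cite{Luo}, so we point out that our own reductions are classical. Quantum computation enters only through Theorem~\ref{thm:LS}. For classical $\mathcal A$, hypothesis $\mathrm H(\theta)$ can be replaced throughout by the corresponding classical hardness of the Module-LWE problem of Section~\ref{sec:mlwe}, with modulus $2^{O(\log^4d)}$.

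\subsection{Search and decision at the threshold}

In this subsection we assume $\mathrm H(\theta)$ for some $\theta>1/2$, and $(1+\epsilon)L\le K\le CL$.

\begin{coro}\label{coro:search}
Fix $0<\kappa<2-1/\theta$, and suppose $1\le\mu\le2^{L^\kappa}$. Then every polynomial time algorithm finds a satisfying assignment of $\bfPhi(n,m)$ with probability $o(1)$. If also $\mu\to\infty$, then $\bfPhi(n,m)$ is satisfiable w.h.p.
\end{coro}

\begin{coro}\label{coro:decision}
Suppose $\mu\to\mu_0\in(0,\infty)$. Then $\bfPhi(n,m)$ is satisfiable with probability $1-e^{-\mu_0}+o(1)$, and for every polynomial time algorithm $\mathcal A$,
\[
\pr(\mathcal A\text{ accepts }\bfPhi\mid\bfPhi\text{ satisfiable})-\pr(\mathcal A\text{ accepts }\bfPhi\mid\bfPhi\text{ unsatisfiable})\to0.
\]
In particular, for $\mu_0=\ln2$ every such algorithm decides satisfiability correctly with probability $1/2+o(1)$.
\end{coro}

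The statements about the probability of satisfiability are unconditional, and for $K$-SAT they are due to \cite{FW,CF}. We reprove them along the way.

For a formula $\Psi$, let $\Psi'$ be obtained by choosing $\sigma$ uniformly and redrawing each clause violated by $\sigma$ until it is satisfied. Then $\bfPhi'$ has the law of $\bfPhi^*$.

\begin{lemma}\label{lem:onemore}
If $|\log\mu|=o(L)$, then $Z(\bfPhi')=Z(\bfPhi)+1$ w.h.p.
\end{lemma}

\begin{proof}
We have $mp^2=n^{-\Omega(1)}$ and $\lambda:=mp/(1-p)=n\ln2+o(L)$. Fix $\sigma$. W.h.p.\ it does not satisfy $\bfPhi$. So it suffices to show that w.h.p.\ no $\sigma'\notin\Gamma\sigma$ satisfies exactly one of $\bfPhi,\bfPhi'$.

Let $\vartheta$ be the probability that a uniform clause is violated by $\sigma'$, given that it is violated by $\sigma$. A clause of $\bfPhi'$ is violated by $\sigma'$ with probability $p(1-\vartheta)/(1-p)\in[p(1-\vartheta),2p]$. Hence $\sigma'$ satisfies $\bfPhi'$ with probability at most $(1-p)^me^{\lambda\vartheta}$, and satisfies both formulas with probability at least $(1-p-2p^2)^m$. It satisfies exactly one with probability at most
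\[
|\Gamma|\,\mu\,2^{-n}\big(e^{\lambda\vartheta}-1+O(mp^2)\big).
\]
If $\sigma'$ differs from $\sigma$ in $j$ or $n-j$ places, where $1\le j\le n/2$, then $\vartheta\le\vartheta_j:=(1-j/n)^K+(j/n)^K$. The only other case is $\sigma'=-\sigma$ for $K$-SAT, where $\vartheta=0$. Since $\mu=n^{o(1)}$, it remains to prove
\[
\sum_{1\le j\le n/2}\binom nj2^{-n}\big(e^{\lambda\vartheta_j}-1\big)=n^{-\Omega(1)}.
\]
Let $c>0$ be small in terms of $\epsilon$. We split the sum into four ranges.
\begin{itemize}
\item For $j\le cn/K$ we have $\vartheta_j\le1-(1-c)Kj/n$. The $j$th term is at most $n^{o(1)}(n2^{-(1-2c)K})^j$, and these terms sum to $n^{-\Omega(1)}$.
\item For $cn/K<j\le n/\sqrt K$ we have $\binom nj=2^{o(n)}$ and $\vartheta_j\le e^{-c}+o(1)$, so each term is $e^{-\Omega(n)}$.
\item For $n/\sqrt K<j\le(1/2-c)n$ we have $\binom nj2^{-n}=e^{-\Omega(n)}$ and $\vartheta_j=o(1)$, with the same result.
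\item For larger $j$ we have $\lambda\vartheta_j\le2n(1/2+c)^K=n^{-\Omega(1)}$.\qedhere
\end{itemize}
\end{proof}

For a function $F$ from formulas to $[0,1]$, put $\mathsf TF(\Psi)=\E F(\Psi')$. Lemma~\ref{lem:onemore} and (\ref{eq:sizebias}) give, uniformly in $F$ and $i\ge0$,
\begin{equation}\label{eq:shift}
\E\big[\mathsf TF(\bfPhi)\,\one\{Z(\bfPhi)=i\}\big]=\frac{i+1}{\mu}\,\E\big[F(\bfPhi)\,\one\{Z(\bfPhi)=i+1\}\big]+o(1).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{coro:search}]
Taking $F=1$ and $i=0$ in (\ref{eq:shift}) gives $\pr(Z(\bfPhi)=0)\le1/\mu+o(1)$, which proves the last claim.

Suppose an algorithm satisfies $\bfPhi(n,m)$ with probability $\alpha_n$. Consider the following test on formulas with $m+\lceil n/p\rceil=O(2^Kn)$ clauses. Run the algorithm on the first $m$ clauses, and accept if its output satisfies the others. A uniform formula is accepted with probability at most $e^{-n}$. A planted formula is accepted whenever the output lies in $\Gamma\sigma$. By (\ref{eq:sizebias}) and the sentence following it, this has probability exactly $\alpha_n/\mu$. Apply Theorem~\ref{thm:main} with some $\kappa'\in(\kappa,2-1/\theta)$. It gives $\alpha_n\le\mu\,(2^{-L^{\kappa'}}+e^{-n})=o(1)$.
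\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:decision}]
Write $Z=Z(\bfPhi)$. Its laws are tight because $\E Z=\mu$. So (\ref{eq:shift}) with $F=1$ shows that $Z$ converges in law to a Poisson variable with mean $\mu_0$. Dividing (\ref{eq:shift}) by $\pr(Z=i)$ now gives, for fixed $i$,
\[
\E[\mathsf TF\mid Z=i]=\E[F\mid Z=i+1]+o(1).
\]
Let $F$ be the acceptance probability of $\mathcal A$. Pass to any subsequence along which all the limits $a_i=\lim\E[F\mid Z=i]$ exist. For fixed $j\ge0$,
\[
\E\,\mathsf T^jF(\bfPhi)\to e^{-\mu_0}\sum_{i\ge0}\frac{\mu_0^i}{i!}\,a_{i+j}.
\]
The function $\mathsf T^jF$ is the acceptance probability of a polynomial time algorithm, and $\E\,\mathsf T^{j+1}F(\bfPhi)=\E\,\mathsf T^jF(\bfPhi^*)$. By Theorem~\ref{thm:main} the limit does not depend on $j$. Thus the sequence $b_i=a_{i+1}-a_i$ satisfies $e^{\mu_0\mathsf S}b=0$, where $\mathsf S$ is the left shift on bounded sequences. The operator $e^{\mu_0\mathsf S}$ has inverse $e^{-\mu_0\mathsf S}$, so $b=0$. Hence all the $a_i$ are equal, and the corollary follows by tightness.
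\end{proof}

\section{Module-LWE and its Chinese remainder components}\label{sec:lattice}

In this section we show that any test which distinguishes Module-LWE samples from uniform ones, and looks only at a prescribed set of components, solves SIVP in the worst case.

\subsection{The worst-case reduction}\label{sec:mlwe}

Write $R_q=R/qR$. By \emph{Module-LWE} we mean the following search problem. The secret $s\in R_q^r$ is arbitrary, and so are the noise terms $e_1,\ldots,e_M\in R$, except that their coefficients are at most $d^2$ in absolute value. Here $M=d^2$. The input consists of the pairs $(a_j,\langle a_j,s\rangle+e_j)$ for independent uniform $a_j\in R_q^r$. The task is to find $s$ with probability $1-o(1)$.

\begin{theorem}[Langlois and Stehl\'e {\cite[Theorem 4.7]{LS}}]\label{thm:LS}
For every modulus $q>d$ of known factorization, there is a polynomial time quantum reduction from $\SIVP_\gamma$ on module lattices of degree $N$ and rank $r$, with $\gamma=q\,d^{O(1)}$, to Module-LWE with parameters $N,r,q$.
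\end{theorem}

The statement in \cite{LS} is for the search problem with continuous Gaussian noise of widths at most $\alpha<1$ in the canonical embedding. It requires $\alpha q>2\sqrt r\,\omega(\sqrt{\log N})$ and gives $\gamma=d^{O(1)}/\alpha$. To obtain the form above, take $\alpha=d/q$, multiply the second entry of each sample by $Nq$, and round its coefficients. Before rounding, each noise coefficient is Gaussian of width at most $d\sqrt N$ and is independent of the $a_j$. So the bound $d^2$ fails with probability $e^{-\Omega(d)}$.

\subsection{Choice of parameters}

Let $K\le CL$, and let $t$ be an integer with $1\le t\le K/\ell^3$. It will be the number of samples used for one clause. Let $N$ be the largest power of two not exceeding $K/(t\ell^2)$, and put
\[
U=\lceil K\ell/t\rceil,\qquad B=\lceil L^8\rceil,\qquad J=\lceil U/N\rceil+1=O(\ell^3).
\]
Choose distinct primes $q_1,\ldots,q_J\equiv1\pmod{2N}$ with $2BN<q_j\le L^{c_0}$, where $c_0$ is an absolute constant. To see that they exist, take for each prime $w\in[B,2B]$ the least prime congruent to $1$ modulo $2Nw$. By Linnik's theorem it is at most $(2Nw)^{O(1)}$, and therefore it arises from only $O(1)$ values of $w$. Set
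\[
q=q_1\cdots q_J,\qquad r=\lfloor L/(2c_0\ell)\rfloor.
\]
For large $n$ we have $N\le r$, $d\le L^2$, and
\begin{equation}\label{eq:params}
q_j^r\le\sqrt n,\qquad d=\Theta\Big(\frac{KL}{t\ell^3}\Big),\qquad \log q=O(\ell^4)=O(\log^4d).
\end{equation}
Let $\cE\subset R$ be the set of elements with all coefficients in $[-B,B]$. Then
\begin{equation}\label{eq:short}
|\cE|^t=2^{o(K)},\qquad tN=o(K).
\end{equation}

The polynomial $X^N+1$ has $N$ distinct roots modulo each $q_j$. Hence $R_q$ is a product of $JN\ge U+N$ prime fields $F_u$, which we call \emph{components}. A subscript $u$ denotes the image in $F_u$. The next lemma is the usual distance bound for codes from number fields \cite{Gur}.

\begin{lemma}\label{lem:distance}
Two distinct elements of $\cE$ agree in fewer than $N$ components.
\end{lemma}

\begin{proof}
Let $\delta\ne0$ be their difference. The size of $R/\delta R$ is the product of $|\delta(\omega)|$ over the complex roots $\omega$ of $X^N+1$, so it is at most $(2BN)^N$. This ring maps onto the product of the fields $F_u$ with $\delta_u=0$, and each of them has more than $2BN$ elements.
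\end{proof}

\subsection{From distinguishing to finding short vectors}

For $s\in R_q^r$ and a probability measure $\chi$ on $\cE$, the \emph{source} $(s,\chi)$ produces independent samples $(a,b)$. Here $a\in R_q^r$ is uniform, $e\sim\chi$ is independent of $a$, and $b=\langle a,s\rangle+e$. We always require $s_u\ne0$ for all $u$. The \emph{null source} produces uniform pairs $(a,b)$.

\begin{prop}\label{prop:lattice}
Suppose there is a test with running time $n^{O(1)}$ which has the following property for infinitely many $n$. Given any set $W$ of $U$ components, it reads only $(a_u,b_u)_{u\in W}$ from each sample, and its acceptance probability on every source $(s,\chi)$ differs by at least $1/n$ from that on the null source. Then, for these $n$, Module-LWE with parameters $N,r,q$ can be solved in time $2^{O(L)}$. Consequently $\SIVP_\gamma$ with $\gamma=2^{O(\log^4d)}$ can be solved in quantum time $2^{O(L)}$.
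\end{prop}

\begin{proof}
\emph{Simulating a source.} Let $(a_j,b_j)_{j\le M}$ be the input. Adding $\langle a_j,s'\rangle$ to $b_j$ for a known uniform $s'$, we may assume that $s$ is uniform. Then all $s_u$ are nonzero with probability $1-n^{-\Omega(1)}$.

To produce a sample, draw $z\in\{0,1\}^M$ uniformly and output $\sum_jz_j(a_j,b_j)$. Its noise $e(z)=\sum_jz_je_j$ lies in $\cE$, since $d^4\le B$. Let $\chi$ be the law of $e(z)$. The maps $h(z)=\sum_jz_ja_j$ form a universal family, because the difference of two distinct vectors $z$ has an entry $\pm1$. By the leftover hash lemma with side information \cite[Lemma 2.4]{DORS}, the total variation distance between $(h,h(z),e(z))$ and $(h,\text{uniform},e(z))$ is at most
\[
\tfrac12\big(q^d\,|\cE|\,2^{-M}\big)^{1/2}\le2^{-M/3}=n^{-\omega(1)}.
\]
Given $h$, the samples are independent. So $n^{O(1)}$ of them may be treated as coming from the source $(s,\chi)$.

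\emph{Finding one more component.} Suppose $s_u$ is known for fewer than $N$ components. Let $W$ consist of $U$ of the others. Let $\alpha_k$ be the acceptance probability of the test when $b_u$ is replaced by a fresh uniform element for the first $k$ components of $W$. Then $|\alpha_0-\alpha_U|\ge1/n$. Estimate all $\alpha_k$ to within $1/(10nU)$ by repetition, and choose $k$ so that the estimates of $\alpha_{k-1}$ and $\alpha_k$ differ by at least $0.8/(nU)$. Let $u$ be the $k$th component of $W$.

For each of the at most $\sqrt n$ guesses $g\in F_u^r$, consider the following experiment. Randomize the first $k-1$ components as before, and replace $(a_u,b_u)$ by $(a_u+v,b_u+\langle v,g\rangle)$, with a fresh uniform $v\in F_u^r$ for each sample. The new second entry equals
\[
\langle a_u+v,s_u\rangle+e_u+\langle v,g-s_u\rangle,
\]
and $v$ is independent of $a_u+v$. Hence the test accepts with probability $\alpha_{k-1}$ if $g=s_u$, and $\alpha_k$ otherwise. Estimates of the same accuracy identify $s_u$, with exponentially small probability of error.

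\emph{Finding the rest.} Once $s_u$ is known for $N$ components, so is $e_u=b_u-\langle a_u,s_u\rangle$ in every sample. By Lemma~\ref{lem:distance}, a search through $\cE$ recovers $e$. We subtract it from $n$ samples and find $s$ by Gaussian elimination in each field.

The last claim follows from Theorem~\ref{thm:LS} and (\ref{eq:params}). If $n$ is not supplied with the input, we try all $2^{O(L)}$ values that lead to the given parameters and keep the best answer.
\end{proof}

\section{Turning samples into clauses}\label{sec:clauses}

Fix a set $W$ of $U$ components. We identify it with $[U]$ and call its elements \emph{types}. All estimates below are uniform in $W$ and in the source.

\subsection{Choosing the variables}\label{sec:tuple}

Let $n'=U\lceil n/U\rceil$. A \emph{partition} is a map $\tau:[n']\to[U]$ whose classes have equal size. Given $\tau$, attach to each $i$ a vector $g_i\in F_{\tau(i)}^r$, as evenly as possible within each class. By (\ref{eq:params}), each vector is used at most $2n'/(U|F_u|^r)$ times in class $u$. For a source $(s,\chi)$, put
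\[
\xi_i=\langle g_i,s_{\tau(i)}\rangle.
\]
These labels are unknown to the reduction. For $\bfu=(u_1,\ldots,u_K)\in[U]^K$, let $A(\bfu)\subset[K]$ be the set of positions whose type occurs more than $t$ times in $\bfu$.

\medskip\noindent\textbf{Tuple sampler}
\begin{enumerate}
\item Take $t$ fresh samples. For each type $u$, stack their components into $\bfa_u\in F_u^{t\times r}$ and $\bfb_u\in F_u^t$, and draw a uniform invertible $t\times t$ matrix $\Lambda_u$ over $F_u$.
\item Draw $\bfu\in[U]^K$ uniformly and put $A=A(\bfu)$. If $v\notin A$ is the $k$th position of type $u$, let $h_v$ be the $k$th row of $\Lambda_u\bfa_u$. For $v\in A$, draw $h_v\in F_{u_v}^r$ uniformly.
\item Independently for each $v$, pick an index $i_v$. Each $i$ with $\tau(i)=u_v$ and $g_i=h_v$ is picked with probability $U|F_{u_v}|^r/(2n')$, and nothing is picked with the remaining probability. Unless this yields a tuple $S=(i_1,\ldots,i_K)$ of distinct elements of $[n]$, restart from Step 1.
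\item Call every $\bfe'\in\cE^t$ a \emph{candidate}. If $v\notin A$ is the $k$th position of type $u$, let $X_v(\bfe')$ be the $k$th entry of $\Lambda_u(\bfb_u-\bfe'_u)$. Output $S$ and all the values $X_v(\bfe')$.
\end{enumerate}

For a source $(s,\chi)$, the \emph{true} candidate is the actual noise $\bfe$ of the $t$ samples, and the others are \emph{false}. For the null source all candidates are false. Since $\bfb_u-\bfe_u=\bfa_us_u$, the true candidate satisfies
\begin{equation}\label{eq:true}
X_v(\bfe)=\xi_{i_v}\qquad\text{for all }v\notin A.
\end{equation}

\begin{lemma}\label{lem:tuple}
Each attempt succeeds with probability $(1-o(1))2^{-K}$, and the output $S$ is a uniform tuple of distinct variables. Given $S$, the pair $(\Lambda,\bfe)$ has its original law. For the null source the same holds for $(\Lambda,\bfb)$.
\end{lemma}

\begin{proof}
Condition on $(\Lambda,\bfe)$, or on $(\Lambda,\bfb)$ for the null source. For every $\bfu$ the vectors $h_v$ are independent and uniform. So each tuple in $[n']^K$ is picked with probability
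\[
\prod_{v}\frac1U\cdot\frac1{|F_{u_v}|^r}\cdot\frac{U|F_{u_v}|^r}{2n'}=(2n')^{-K},
\]
whatever the conditioning. All but a fraction $o(1)$ of these tuples consist of distinct elements of $[n]$.
\end{proof}

In particular, the law of $\tau_S=(\tau(i_1),\ldots,\tau(i_K))$ has density at most $2$ with respect to the uniform law on $[U]^K$.

\subsection{Choosing the signs}

For the rest of this section $K$ and $m$ are as in Theorem~\ref{thm:main}, and $t=\lceil L^\kappa\rceil$ with $0<\kappa<1$. Thus $L^{O(1)}=2^{o(t)}$ and $n^{-\Omega(1)}=2^{-\omega(t)}$.

Let $A'$ have the law of $A(\bfu)$ for uniform $\bfu$, and put
\[
\beta=\pr(A'=\emptyset),\qquad \zeta=\E\big[4^{|A'|}\one\{A'\ne\emptyset\}\big].
\]
Given distinct types occur exactly $k_1,k_2,\ldots$ times with probability at most $\prod_j(K/U)^{k_j}/k_j!$. Since $K/U\le t/\ell$,
\begin{equation}\label{eq:zeta}
1-\beta\le\zeta\le\Big(1+\sum_{k>t}(4e/\ell)^k\Big)^U-1=2^{-\omega(t)}.
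\end{equation}
The number $\beta$ can be computed exactly: it is $K!\,U^{-K}$ times the coefficient of $z^K$ in $(\sum_{k\le t}z^k/k!)^U$.

Define $f:F_u\to\{-1,1\}$ to be $1$ on $\{0,\ldots,(|F_u|-1)/2\}$ and $-1$ elsewhere. Let $\eta\in\{-1,1\}^n$. For $y\in\{-1,1\}^K$ and $A\subset I\subset[K]$, we say that a candidate $\bfe'$ \emph{matches $y$ off $I$} if
\[
\big(\eta_{i_v}f(X_v(\bfe'))\big)_{v\notin I}\in\Gamma\,(y_v)_{v\notin I}.
\]
Let $\widehat H_I$ be the indicator that some candidate matches $y$ off $I$.

\medskip\noindent\textbf{Formula generator.}
Draw a uniform partition $\tau$ and a uniform $\eta$. Repeat the following until $m$ clauses have been kept. Run the tuple sampler, and independently draw a uniform $y$ and a copy of $A'$. Keep the clause $(S,y)$ with probability $w/3$, where
\begin{equation}\label{eq:weight}
w=1-\widehat H_A+\beta^{-1}\one\{A=\emptyset\}\big(\widehat H_{A'}-\widehat H_\emptyset\big).
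\end{equation}

Note that $w=0$ if $\widehat H_A=1$, and $1\le w\le3$ otherwise. The last term of (\ref{eq:weight}) is the compensation described in the introduction.

\begin{prop}\label{prop:generator}
The generator runs in time $n^{O(1)}$. Its output is within total variation distance $2^{-\omega(t)}$ of $\bfPhi(n,m)$ for the null source, and of $\bfPhi^*(n,m)$ for every source $(s,\chi)$.
\end{prop}

We first show that the false candidates can be ignored. For a source $(s,\chi)$, define the hidden assignment by $\sigma_i=\eta_if(\xi_i)$. It is uniform and independent of $\tau$. Let $H_I$ be the indicator that the true candidate matches $y$ off $I$. Put $x=(y_v\sigma_{i_v})_{v\le K}$. By (\ref{eq:true}),
\[
H_I=H_I(x)=\one\big\{(x_v)_{v\notin I}\in\Gamma\,(1,\ldots,1)\big\},
\]
and we use this formula to define $H_I$ for every $I\subset[K]$. Thus $H_\emptyset=1$ exactly when $\sigma$ violates $(S,y)$, and $\E H_I(x)\le p2^{|I|}$ for uniform $x$.

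Let $\bar w(S,y)$ be the expression (\ref{eq:weight}) with $H$ in place of $\widehat H$, averaged over $A'$. For the null source put $\bar w=1$. Let $P$ be the uniform law on clauses, and let $Q_\tau$ be the probability measure proportional to $\bar w\,dP$. For a source $(s,\chi)$ it depends only on $\tau$ and $\sigma$.

\begin{lemma}\label{lem:false}
Given $\tau$ and $\eta$, each round keeps its clause with probability at least $1/3-o(1)$, and the output is within total variation distance $n^{-\Omega(1)}$ of $Q_\tau^{\otimes m}$.
\end{lemma}

\begin{proof}
Consider a source $(s,\chi)$. Fix $S$, $y$, a set $I\supset A$, the noise $\bfe$ and a false candidate $\bfe'$. By Lemma~\ref{lem:distance}, $\bfe_u=\bfe'_u$ for fewer than $N$ types. These types occupy at most $tN$ positions outside $A$. For the other types, Lemma~\ref{lem:tuple} shows that the vectors $\Lambda_u(\bfe_u-\bfe'_u)$ are independent and uniform on $F_u^t\setminus\{0\}$. The differences $X_v(\bfe')-\xi_{i_v}$ are distinct entries of these vectors. So at $j\ge1$ positions of such a type, the signs $f(X_v(\bfe'))$ take prescribed values with probability at most
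\[
\frac{|F_u|}{|F_u|-1}\Big(\frac{|F_u|+1}{2|F_u|}\Big)^j\le2^{-j}(1+2/B)^j.
\]
For the null source the $X_v(\bfe')$ are independent and uniform, and the same bound holds. In both cases, by (\ref{eq:short}), some false candidate matches $y$ off $I$ with probability at most
\[
2\,|\cE|^t\,(1+2/B)^K\,2^{-(K-|I|-tN)}=2^{|I|-K+o(K)}.
\]
Let $\widehat w(S,y)=\E[w\mid S,y]$. Applying this bound with $I=A$, and with $I=A'$ when $A=\emptyset$, and using $\E2^{|A'|}\le2$, we get
\[
|\widehat w-\bar w|\le2^{|A|-K+o(K)}.
\]
At every clause either $\bar w\ge1$, or $H_A=1$ and $\bar w=\widehat w=0$. Also $\E_P4^{|A|}\le2(1+\zeta)$. Hence
\[
\big\|\sqrt{\widehat w}-\sqrt{\bar w}\big\|_{L^2(P)}\le\|\widehat w-\bar w\|_{L^2(P)}\le2^{-K+o(K)}.
\]
Moreover $\E_P\bar w\ge1-p\,\E_P2^{|A|}=1-o(1)$, which gives the first claim.

The kept clauses are independent, with law proportional to $\widehat w\,dP$. By the last two estimates this law is within Hellinger distance $2^{-K+o(K)}$ of $Q_\tau$. The squared Hellinger distance is subadditive over products. So the total variation distance in the lemma is at most $\sqrt m\,2^{-K+o(K)}\le\sqrt n\,2^{-K/2+o(K)}=n^{-\Omega(1)}$.
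\end{proof}

\subsection{Averaging over the partition}

Fix $\sigma$, and let $Q$ be the uniform law on clauses satisfied by $\sigma$.

\begin{lemma}\label{lem:average}
For a uniform partition $\tau$, the mixture $\E_\tau Q_\tau^{\otimes m}$ is within total variation distance $2^{-\omega(t)}$ of $Q^{\otimes m}$.
\end{lemma}

\begin{proof}
Put $G_I=H_I-H_\emptyset\in\{0,1\}$. Then $\bar w=1-H_\emptyset(x)+\Delta(\tau_S,x)$, where
\[
\Delta(\bfu,x)=-G_{A(\bfu)}(x)+\beta^{-1}\one\{A(\bfu)=\emptyset\}\,\E_{A'}G_{A'}(x).
\]
The function $\Delta$ vanishes when $H_\emptyset(x)=1$, and $|\Delta|\le2$. For uniform $\bfu$ and $x$,
\begin{equation}\label{eq:norm}
\E|\Delta|\le2\,\E G_{A'}(x)\le2p\zeta,\qquad \E\Delta^2\le4p\zeta.
\end{equation}
For each $x$, the function $\Delta(\cdot,x)$ has mean zero. It is also invariant under relabelling the types, so its conditional mean given any one coordinate $u_v$ is constant, and hence zero. Its orthogonal (Hoeffding) decomposition therefore contains only terms involving at least two coordinates.

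Write $\Delta_\tau=\Delta(\tau_S,x)$. Then $dQ_\tau/dQ=(1+\Delta_\tau)/(1+c_\tau)$, where $c_\tau=\E_Q\Delta_\tau=O(p)$. Let $\tau'$ be an independent uniform partition, and let $D$ be the chi-square divergence of the mixture from $Q^{\otimes m}$. Then
\begin{align}
1+D&=\E_{\tau,\tau'}\Big(1+\frac{\E_Q[\Delta_\tau\Delta_{\tau'}]-c_\tau c_{\tau'}}{(1+c_\tau)(1+c_{\tau'})}\Big)^m\notag\\
&\le\E_{\tau,\tau'}\exp\Big(2m\,\big|\E_Q[\Delta_\tau\Delta_{\tau'}]\big|+O(mp^2)\Big).\label{eq:chi}
\end{align}

Fix $\tau,\tau'$. Let $\E_0$ denote expectation over uniform $S\in[n']^K$ and uniform $x$. Let $\mathcal B$ be the event that $S$ has a repeated entry or an entry above $n$. Then
\[
\big|\E_Q[\Delta_\tau\Delta_{\tau'}]\big|\le2\big|\E_0[\Delta_\tau\Delta_{\tau'}]\big|+2\,\E_0\big[|\Delta_\tau\Delta_{\tau'}|\one_{\mathcal B}\big].
\]
Given $\tau_S$, or given $\tau'_S$, the event $\mathcal B$ has probability at most $(K^2+KU)U/n$. By the Cauchy--Schwarz inequality and (\ref{eq:norm}), the second term is at most $p\zeta L^{O(1)}/n$.

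For the first term, consider the doubly stochastic matrix
\[
T_{uu'}=\frac U{n'}\,\big|\{i:\tau(i)=u,\ \tau'(i)=u'\}\big|.
\]
It fixes the constant vectors and preserves their orthogonal complement, on which it has some norm $\rho\le1$. Under $\E_0$ the pairs $(\tau(i_v),\tau'(i_v))$ are independent with law $T/U$. With the inner product of the uniform law on $[U]^K$, we get
\[
\big|\E_0[\Delta_\tau\Delta_{\tau'}]\big|=\big|\E_x\langle\Delta(\cdot,x),T^{\otimes K}\Delta(\cdot,x)\rangle\big|\le\rho^2\,\E\Delta^2\le4p\zeta\rho^2.
\]
The exponent of $\rho$ is $2$ because $\Delta(\cdot,x)$ has no terms of order $0$ or $1$.

Each $T_{uu'}$ is the mean of $n'/U$ indicators sampled without replacement, and $\rho\le U\max_{u,u'}|T_{uu'}-1/U|$. Hoeffding's inequality gives
\[
\pr(n\rho^2\ge z)\le2U^2e^{-2z/U^3},\qquad z\ge0.
\]
Integrating, $\E e^{an\rho^2}\le1+2aU^5$ for $0\le a\le U^{-3}$. Since $mp=O(n)$, the exponent in (\ref{eq:chi}) is at most $O(\zeta)\,n\rho^2+\zeta L^{O(1)}+O(np)$. By (\ref{eq:zeta}) we conclude that
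\[
D\le\zeta L^{O(1)}+O(np)=2^{-\omega(t)}.
\]
The total variation distance is at most $\sqrt D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generator}]
A round takes expected time $2^{O(K)}n^{O(1)}$, by Lemma~\ref{lem:tuple} and (\ref{eq:short}), and keeps its clause with constant probability. For the null source $Q_\tau=P$, so Lemma~\ref{lem:false} suffices. For a source $(s,\chi)$, combine Lemmas~\ref{lem:false} and~\ref{lem:average} with the fact that $\sigma$ is uniform and independent of $\tau$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:refute}}\label{sec:proofs}

For refutation we do not need the planted law, only satisfiability. On the other hand, $m$ may now be far larger than $4^K$, so the error in Lemma~\ref{lem:false} is too large. We use a second generator, which is exact on the null source. We state its properties, deduce the two theorems, and then construct it.

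\begin{prop}\label{prop:exact}
Let $K$ and $m$ be as in Theorem~\ref{thm:refute}, and let $t=1$. There is a generator with running time $n^{O(1)}$ which reads only the components in $W$ and has the following properties. For the null source its output has the law of $\bfPhi(n,m)$. For every source $(s,\chi)$ its output is satisfiable w.h.p.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Increasing $\kappa$ slightly, we may assume it is rational. Suppose the bound fails for infinitely many $n$, and let $t=\lceil L^\kappa\rceil$. By Proposition~\ref{prop:generator}, running $\mathcal A$ on the output of the formula generator distinguishes every source from the null source with advantage at least $2^{-t}-2^{-\omega(t)}\ge1/n$. Proposition~\ref{prop:lattice} then solves $\SIVP_\gamma$ in time $2^{O(L)}$, in dimension $d=\Theta(L^{2-\kappa}/\ell^3)$. Since $\theta(2-\kappa)>1$, this contradicts $\mathrm H(\theta)$.
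\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refute}]
Run the refutation algorithm on the formula of Proposition~\ref{prop:exact}. For infinitely many $n$ it succeeds with probability bounded away from zero on the null source, and with probability $o(1)$ on every source $(s,\chi)$. Now apply Proposition~\ref{prop:lattice} and (\ref{eq:params}). If $K\ge L^\delta$ and $\theta(1+\delta)>1$, then $L=o(d^\theta)$, which gives the last claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:exact}}

\begin{proof}
Fix any partition $\tau$ and run the tuple sampler $m$ times. By Lemma~\ref{lem:tuple} the tuples $S_1,\ldots,S_m$ are independent and uniform. Let $\sgn:F_u\to\{-1,0,1\}$ be the odd function equal to $1$ on $\{1,\ldots,(|F_u|-1)/2\}$.

\emph{The generator.} Call a tuple \emph{poor} if $|A|>K/10$, or if some candidate has $X_v(\bfe')=0$ at more than $K/10$ positions. Mark all poor tuples. Then, as long as some unmarked tuple has at least $K/4$ of its variables in marked tuples, mark it too. Give each marked tuple a uniform sign vector $y$.

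A position $v$ of an unmarked tuple is \emph{live} if $v\notin A$ and $i_v$ lies in no marked tuple. Choose its sign vector uniformly among the $y$ with the following property:
\begin{equation}\label{eq:allowed}
\text{for every candidate $\bfe'$ and every $\nu\in\Gamma$, some live $v$ has }\sgn\,X_v(\bfe')=-\nu y_v.
\end{equation}
Each candidate is nonzero at more than $K/2$ live positions. So (\ref{eq:allowed}) fails for at most a fraction $2|\cE|2^{-K/2}<1$ of the vectors $y$, and the choice is possible. The running time is polynomial in $n$, $m$ and $2^K$.

\emph{The null source.} Condition on $S_1,\ldots,S_m$. By Lemma~\ref{lem:tuple}, the scalars $\Lambda_u$ in all the runs are independent, uniform on $F_u\setminus\{0\}$, and independent of the $\bfb_u$. Fix one run and one position $v\notin A$, of type $u$. No other position of this tuple has type $u$. Replacing $\Lambda_u$ by $-\Lambda_u$ preserves the law and negates $X_v(\bfe')$ for all $\bfe'$. It changes neither the marks nor the live positions, and it reflects the set of permitted $y$ in coordinate $v$. For $v\in A$ that set is already symmetric in coordinate $v$. Hence the joint law of all $mK$ signs is invariant under flipping any one of them, so it is uniform.

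\emph{Few tuples are poor.} From now on consider a source $(s,\chi)$. In one attempt of the sampler, the $\bfb_u$ are independent and uniform because $s_u\ne0$, and they are independent of $\bfu$. Also $X_v(\bfe')=0$ exactly when $\bfb_{u_v}=\bfe'_{u_v}$. If $|A|>K/10$, then more than $K/20$ positions repeat an earlier type, and each does so with conditional probability at most $K/U\le1/\ell$. Conditioning on the success of the attempt costs a factor at most $2^{K+1}$. So a tuple is poor with probability at most
\[
2^{K+1}\big(2^K\ell^{-K/20}+|\cE|\,2^KB^{-K/10}\big)=2^{-\omega(K)}.
\]
Since $m\le2^{CK}n$, Markov's inequality shows that w.h.p.\ the number $j_0$ of poor tuples is at most $n2^{-K}/2$.

\emph{Few tuples are marked.} We claim that w.h.p., for every $1\le j\le n2^{-K}$, any $j$ of the tuples contain more than $0.9Kj$ variables in total. If $j$ given tuples do not, then at least $Kj/10$ of their entries repeat an earlier entry. Each does so with conditional probability at most $2Kj/n$. The probability of a failure at size $j$ is therefore at most
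\[
\binom mj2^{Kj}\Big(\frac{2Kj}n\Big)^{Kj/10}\le\Big[2eK\,2^{(C+1)K}\big(2K2^{-K}\big)^{K/10-1}\Big]^j.
\]
The bracket tends to zero, which proves the claim.

If $j_0=0$, nothing is marked. Otherwise, suppose the marking reaches $2j_0$ tuples. These contain at most $Kj_0+\frac34Kj_0<0.9K\cdot2j_0$ variables, contradicting the claim. So w.h.p.\ at most $n2^{-K}$ tuples are marked.

\emph{A satisfying assignment.} By the claim and Hall's theorem, we can reserve two variables in each marked tuple, with no variable reserved twice. Set the two variables so that one agrees with its sign in $y$ and the other does not. This satisfies every marked clause. For each variable $i$ that lies in no marked tuple and has $\xi_i\ne0$, set $\sigma_i=\sgn\,\xi_i$. Set the remaining variables arbitrarily. For an unmarked clause, apply (\ref{eq:allowed}) to the true candidate. By (\ref{eq:true}) it gives $\sigma_S\ne\nu y$ for every $\nu\in\Gamma$, so this clause is satisfied as well.
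\end{proof}

\begin{thebibliography}{KMOW17}

\bibitem[AC08]{AC} D.~Achlioptas and A.~Coja-Oghlan, \emph{Algorithmic barriers from phase transitions}, FOCS 2008.

\bibitem[BBTV24]{BBTV} K.~Bangachev, G.~Bresler, S.~Tiegel and V.~Vaikuntanathan, \emph{Near-optimal time-sparsity trade-offs for solving noisy linear equations}, arXiv:2411.12512.

\bibitem[BH21]{BH} G.~Bresler and B.~Huang, \emph{The algorithmic phase transition of random $k$-SAT for low degree polynomials}, FOCS 2021; arXiv:2106.02129.

\bibitem[BT06]{BT} A.~Bogdanov and L.~Trevisan, \emph{On worst-case to average-case reductions for NP problems}, SIAM J. Comput. 36 (2006).

\bibitem[CF08]{CF} A.~Coja-Oghlan and A.~Frieze, \emph{Random $k$-SAT: the limiting probability for satisfiability for moderately growing $k$}, Electron. J. Combin. 15 (2008).

\bibitem[CKT91]{CKT} P.~Cheeseman, B.~Kanefsky and W.~Taylor, \emph{Where the really hard problems are}, IJCAI 1991.

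\bibitem[CS88]{CS} V.~Chv\'atal and E.~Szemer\'edi, \emph{Many hard examples for resolution}, J. ACM 35 (1988).

\bibitem[DORS08]{DORS} Y.~Dodis, R.~Ostrovsky, L.~Reyzin and A.~Smith, \emph{Fuzzy extractors: how to generate strong keys from biometrics and other noisy data}, SIAM J. Comput. 38 (2008).

\bibitem[DS16]{DS} A.~Daniely and S.~Shalev-Shwartz, \emph{Complexity theoretic limitations on learning DNF's}, COLT 2016.

\bibitem[Fei02]{Feige} U.~Feige, \emph{Relations between average case complexity and approximation complexity}, STOC 2002.

\bibitem[FW05]{FW} A.~Frieze and N.~Wormald, \emph{Random $k$-SAT: a tight threshold for moderately growing $k$}, Combinatorica 25 (2005).

\bibitem[GMZ23]{GMZ} D.~Gamarnik, E.~Mossel and I.~Zadik, \emph{Sharp thresholds imply circuit lower bounds: from random 2-SAT to planted clique}, arXiv:2311.04204.

\bibitem[GS14]{GS} D.~Gamarnik and M.~Sudan, \emph{Performance of the Survey Propagation-guided decimation algorithm for the random NAE-$K$-SAT problem}, arXiv:1402.0052.

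\bibitem[Gur03]{Gur} V.~Guruswami, \emph{Constructions of codes from number fields}, IEEE Trans. Inform. Theory 49 (2003).

\bibitem[HS25]{HS} B.~Huang and M.~Sellke, \emph{Strong low degree hardness for stable local optima in spin glasses}, arXiv:2501.06427.

\bibitem[KMOW17]{KMOW} P.~Kothari, R.~Mori, R.~O'Donnell and D.~Witmer, \emph{Sum of squares lower bounds for refuting any CSP}, STOC 2017.

\bibitem[LPR13]{LPR} V.~Lyubashevsky, C.~Peikert and O.~Regev, \emph{On ideal lattices and learning with errors over rings}, J. ACM 60 (2013).

\bibitem[LS15]{LS} A.~Langlois and D.~Stehl\'e, \emph{Worst-case to average-case reductions for module lattices}, Des. Codes Cryptogr. 75 (2015); IACR ePrint 2012/090.

\bibitem[Luo26]{Luo} M.-X.~Luo, \emph{Module lattice security (Part IV): probabilistic polynomial quantum attack on Module-LWE over 2-power cyclotomics}, arXiv:2605.17412.

\bibitem[LV26]{LV} H.~Lin and P.~N.~Vasudevan, \emph{Provably subexponential algorithms for bounded-error LWE with few samples}, arXiv:2610.13043.

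\bibitem[Lyu05]{Lyu} V.~Lyubashevsky, \emph{The parity problem in the presence of noise, decoding random linear codes, and the subset sum problem}, RANDOM 2005.

\bibitem[Maj26]{Maj} R.~Majdoddin, \emph{Lowered crossover points of Anthropic's subexponential 3-SAT algorithm}, arXiv:2610.41622.

\bibitem[MSL92]{MSL} D.~Mitchell, B.~Selman and H.~Levesque, \emph{Hard and easy distributions of SAT problems}, AAAI 1992.

\bibitem[Reg09]{Regev} O.~Regev, \emph{On lattices, learning with errors, random linear codes, and cryptography}, J. ACM 56 (2009).

\bibitem[Sch87]{Schnorr} C.~P.~Schnorr, \emph{A hierarchy of polynomial time lattice basis reduction algorithms}, Theoret. Comput. Sci. 53 (1987).

\bibitem[Var26]{Vardi} G.~Vardi, \emph{Hardness of learning juntas and decision trees from subexponential LWE}, arXiv:2611.41514.

\end{thebibliography}

\end{document}
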